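\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{fact}[prop]{Fact}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newcommand{\bt}{\mathbf t}
\newcommand{\bs}{\mathbf s}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\epsilon}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Domino tilings and local dynamics\\ in dimensions $3$ and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study domino tilings of the torus of even side $N$ in dimension $d\ge3$, and the Markov chain which applies random local moves of bounded size. The chain preserves the flux, and some tilings admit no move at all.

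We prove that, for a suitable finite set of moves and from almost every initial tiling, the chain is close to the uniform distribution on tilings of the same flux after $\exp((\log N)^C)$ steps.

The main step is an estimate for the cost of creating two distant holes in a box, valid for all but very rare boundary conditions.
\end{abstract}

\section{Introduction}

A domino tiling of a cubiculated region is a perfect matching of the graph whose vertices are its unit cubes. Our region is the torus $\TT_N=(\ZZ/N)^d$, with $d\ge3$ fixed and $N$ even. A vertex $x$ is black or white according as $\eps(x)=(-1)^{x_1+\dots+x_d}$ is $+1$ or $-1$. A cycle is \emph{alternating} if every second edge is a domino, and to \emph{switch} it is to use the other edges instead. Given $k$, a \emph{local move} switches a cycle of length at most $k$. Flips and trits are examples, of lengths $4$ and $6$.

The \emph{current} of a tiling is $J_i(x)=\eps(x)$ if $\{x,x+e_i\}$ is a domino, and $J_i(x)=0$ otherwise. The sum $\Flux_i=\sum_{x_i=j}J_i(x)$ does not depend on $j$, and the vector $\Flux\in\ZZ^d$ is invariant under local moves if $N>k$.

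Do local moves connect the space of tilings, and how fast do they explore it? We recall what is known.

\begin{itemize}
\item In a simply connected planar region, flips connect all tilings \cite{Th}. Polynomial bounds on mixing times in the plane rely on height functions \cite{LRS,RT}.

\item For $d\ge3$ flips preserve another invariant, the twist \cite{FKMS,KS}. For long cylinders over a fixed regular base, Saldanha \cite{Sa} and Klivans and Saldanha \cite{KS} show that almost all tilings of equal twist are connected by flips.

\item Hartarsky, Lichev and Toninelli \cite{HLT} study local moves in boxes. They show that all components are large, and that there is only one if all sides equal $2$.

\item Chandgotia, Sheffield and Wolfram \cite{CSW} show that no finite set of moves connects all tilings of equal flux of three dimensional tori. They also ask about rates of convergence for their sampling algorithm.

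\item Tilings of the torus can be sampled in polynomial time \cite{JS,KRS}, by chains which create holes and let them travel. These chains do not preserve the flux.
\end{itemize}

We know of no earlier upper bound for the time taken by local moves on large cubes or tori with $d\ge3$. In this paper we prove one. The \emph{local dynamics} $P$ does nothing with probability $1/2$. Otherwise it picks a uniform cycle of length at most $k$ in $\TT_N$ and switches it if it is alternating. Let $\mu_\phi$ be the uniform distribution on tilings of flux $\phi$.

\begin{theo}\label{theo:mix}
For every $d\ge3$ there exist $k_0$ and $C$ such that the following holds for each fixed $k\ge k_0$ and all large even $N$. All but a fraction $N^{-\log N}$ of the tilings $\bt$ of $\TT_N$ satisfy
\[
\|P^T(\bt,\cdot)-\mu_{\Flux(\bt)}\|_{\rm TV}\le N^{-\log N}
\qquad\text{for all } T\ge\exp((\log N)^C).
\]
\end{theo}

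\begin{remark}
Exceptions are unavoidable. Fixing $x_3,\dots,x_d$ and requiring $x_1+x_2\in\{2a,2a+1\}$ partitions $\TT_N$ into zigzag cycles. Tile each in either of its two ways. In the universal cover, $x_1+x_2$ is monotone on the black vertices of any alternating path, and constant only along a zigzag. Thus none of these tilings admits a local move, although many have equal flux.
\end{remark}

Theorem~\ref{theo:mix} follows from an isoperimetric inequality for the space of tilings. From now on $\ell=\log N$, and $\bs\sim\bt$ means that $\bs$ equals $\bt$ or differs from it by a local move.

\begin{theo}\label{theo:iso}
Let $k\ge k_0$ and let $N$ be large and even. Let $\rho\le1$ be a pseudometric on the tilings of $\TT_N$. For independent uniform tilings $\bt,\bt'$,
\[
\EE\big[\rho(\bt,\bt');\ \Flux(\bt)=\Flux(\bt')\big]
\le e^{\ell^C}\,\EE\max_{\bs\sim\bt}\rho(\bt,\bs)+e^{-\ell^{19}}.
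\]
\end{theo}

For instance, taking $\rho(\bt,\bs)=|1_X(\bt)-1_X(\bs)|$ shows that a flux class cannot be split into two large parts with few moves between them.

The idea of the proof is to cut a long alternating cycle into shorter ones. A partly switched cycle leaves two holes, which must be filled within a prescribed box. A carelessly chosen path between them distorts probabilities by a factor exponential in its length. Proposition~\ref{prop:holes} shows that a quasi-polynomial factor suffices. Its proof occupies Sections~\ref{sec:switch} to~\ref{sec:holes}. The central step, in Section~\ref{sec:barrier}, is a kind of Harnack inequality valid for every boundary condition. Sections~\ref{sec:halve}, \ref{sec:torus} and~\ref{sec:local} then pass from large boxes to small boxes, from the torus to large boxes, and from small boxes to local moves. Section~\ref{sec:proof} concludes.

We do not obtain a polynomial bound, although we expect one to hold. We also do not show that $k_0=6$ suffices. Our estimates use periodicity, and the corresponding problem for a box with flat walls remains open.

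\section{Holes and switching}\label{sec:switch}

Constants $c,C>0$ depend only on $d$. We assume $N$ large and omit integer parts.

A \emph{partial tiling} is a matching, and its \emph{holes} are the uncovered vertices. Its current is defined as above. For a region $\Gamma$, let $Z_\Gamma(S)$ be the number of tilings of $\Gamma\setminus S$, and $Z_\Gamma=Z_\Gamma(\emptyset)$. If $Z_\Gamma>0$, $x$ is white and $y$ is black, set
\[ G_\Gamma(x,y)=Z_\Gamma(\{x,y\})/Z_\Gamma. \]
For a torus we write $Z(S)$ and $Z$, and $\cT(S)$ for the set of partial tilings whose set of holes is $S$.

Given two partial tilings, the edges belonging to exactly one of them form disjoint paths and cycles. \emph{Exchanging} the edges of any of these components yields two new partial tilings.

For two tilings $\bt,\bt'$, orient the cycles so that each domino $e$ of $\bt$ points from its black end $b(e)$ to its white end $w(e)$. An \emph{arc} is a portion of a cycle which starts and ends with distinct dominoes $e,e'$ of $\bt$. To \emph{cut} along it, delete $e$ and $e'$ and exchange its remaining edges. The first tiling acquires the holes $b(e),w(e')$, and the second acquires $w(e),b(e')$. We may cut along several disjoint arcs. The original pair is determined by the new pair and the deleted dominoes. This is the encoding of Jerrum and Sinclair \cite{JS}.

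\begin{lemma}\label{lemma:triangle}
If $x'$ is adjacent to $y$ then $G_\Gamma(x,y)\,G_\Gamma(x',y')\le2G_\Gamma(x,y')$.
\end{lemma}

\begin{proof}
Since $G_\Gamma\le1$ on edges, we may assume $x\ne x'$ and $y\ne y'$. Superpose partial tilings with holes $\{x,y\}$ and $\{x',y'\}$. By parity, the path from $y$ ends at $x$ or at $y'$. Exchange it. Now $x'$ and $y$ are holes of the same partial tiling, and we cover them by a domino. We obtain a tiling of $\Gamma$ and a tiling of $\Gamma\setminus\{x,y'\}$, injectively in each of the two cases.
\end{proof}

\begin{coro}\label{coro:start}
Every nonempty set $F$ of edges of $\Gamma$ contains an edge $e$ such that $G_\Gamma(w(e),b(e'))\le2$ for all $e'\in F$.
\end{coro}

\begin{proof}
The relation $G_\Gamma(w(e),b(e'))>2$ is irreflexive, and transitive by Lemma~\ref{lemma:triangle}. Take a maximal element.
\end{proof}

\section{Plugs, floors and flux}\label{sec:plug}

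In this section we work in $\TT_m$, with $m$ large and even and $V=m^d$. We bound the fluctuations of the current from both sides. The method is reflection positivity \cite{FSS}, in transfer matrix form.

Choose a vertical direction, so that each floor is a torus $\cD$ of dimension $d-1$. For \emph{plugs} $p,q\subseteq\cD$, let $A_{p,q}$ be the number of tilings of $\cD\setminus(p\cup q)$ if $p\cap q=\emptyset$, and $0$ otherwise. This is the matrix of \cite{KS}, with unbalanced plugs allowed. It is symmetric, so $Z=\tr A^m=\|A\|_m^m$, where $\|\cdot\|_m$ is the Schatten norm.

For $X\subseteq\cD$, let $a_X$ have entry $1$ at $(p,p\cup X)$ whenever $p\cap X=\emptyset$, and $0$ elsewhere. Then $\|a_X\|\le1$, and $a_XA=Aa_X^T$ counts floors with $X$ removed. We use H\"older's inequality
\begin{equation}\label{eq:holder}
|\tr(A_1O_1\cdots A_mO_m)|\le\prod_j\|A_j\|_m\|O_j\|.
\end{equation}

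\begin{lemma}\label{lemma:gauss}
For every $S\subseteq\TT_m$ and $f:\TT_m\to[-1,1]^d$,
\[ \sum_{\bt\in\cT(S)}e^{\langle f,J\rangle}\le Z\exp\big(C\|f\|_2^2+C\|\nabla f\|_1\big). \]
In particular, $Z(S)\le Z$.
\end{lemma}

\begin{proof}
Split the edges $\{x,x+e_i\}$ into $2d$ classes, by $i$ and the parity of $x_i$. By H\"older's inequality for sums it suffices to treat one class, with $f$ multiplied by $2d$. The edges of a class are disjoint.

Choose a vertical direction other than $e_i$ and group the floors in consecutive pairs. At the cost of a factor $\exp(C\|\nabla f\|_1)$, assume $f$ agrees on paired floors. Facing edges then have weights $e^{g_e}$ and $e^{-g_e}$, with $|g_e|=2d|f_i|$. Two paired floors with holes $X$ and $X'$ contribute the matrix
\[ a_XA\prod_e\Big[\big(1+(e^{g_e}-1)a_e^T\big)\big(1+(e^{-g_e}-1)a_e\big)\Big]Aa_{X'}^T, \]
since matrices of disjoint edges commute. Each bracket is $1+g_e(a_e^T-a_e)+O(g_e^2)$. The linear term is antisymmetric, so the norm is $1+O(g_e^2)$. Apply \eqref{eq:holder}.
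\end{proof}

A cube of side $r$ is \emph{rough} if, for some $i$, the sum of $J_i$ over it exceeds $r^{d-1/8}$ in absolute value.

\begin{coro}\label{coro:rough}
Fix $j$ disjoint cubes of large side $r$. They are all rough for at most $Z\exp(-cjr^{d-1/4})$ elements of $\cT(S)$.
\end{coro}

\begin{proof}
Take $f=\pm cr^{-1/8}e_i$ on each cube and $f=0$ elsewhere. Sum over the $(2d)^j$ choices of signs and directions.
\end{proof}

For the lower bound, give each partial tiling with holes $S$ the weight $\lambda^{|S|}$, where $0<\lambda\le1$. Let $W$ be the total weight and $\nu=\EE|S|/V$. For $x\ne y$ let $\lambda^2g(x-y)$ be the probability that $x,y\in S$, and set $g(0)=0$. Let $D(\kappa)=\frac1d\sum_i\cos\kappa_i$ and $\theta=1-(1-\nu)/d$.

Infrared bounds for dimers are due to Salmhofer and Seiler \cite{SS} and Taggi \cite{Ta}; the latter also uses a transfer matrix to sharpen the bound for $d=3$. We prove the version that we need.

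\begin{lemma}\label{lemma:IR}
Whenever the relevant denominator is nonzero,
\[ -\frac{\theta}{2d(1+D(\kappa))}\le\hat g(\kappa)\le\frac{\theta}{2d(1-D(\kappa))}. \]
Furthermore, there is $c_0\in(0,1)$ such that $\nu\ge c_0\lambda$ if $\lambda V\ge C$.
\end{lemma}

\begin{proof}
Label half-edges by $0$ or $1$. A vertex has weight $\lambda$, $1$ or $0$ according as it carries zero, one or more labels $1$. Put a unitary $2\times2$ matrix $O_e$ on each edge, and weight the edge by the entry given by its two labels. Let $W(O)$ be the total weight, so that $W(I)=W$.

We claim that $|W(O)|\le W$. The matrix $A_j$ of each floor is complex symmetric, and the vertical edges contribute unitary matrices. Moreover, $\|A_j\|_m^m=\tr(A_j\bar A_j)^{m/2}$ is again of the form $W(O')$, now with identities on all vertical edges. Apply \eqref{eq:holder} in each direction in turn.

Take $O_e$ with diagonal entries $\cos s_e$ and off-diagonal entries $\pm\sin s_e$. Let $f(x)=\sum_{e\ni x}\pm s_e$, with opposite signs at the two ends of $e$. The second order term of $W(O)/W$ is
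\[ \tfrac12\langle f,g*f\rangle+\big(g(e_1)-\tfrac12\big)\sum_e s_e^2. \]
Here $g(e_1)=(1-\nu)/2d$ appears because one edge cannot use both off-diagonal entries. Hence $\langle f,g*f\rangle\le\theta\sum s_e^2$. If instead both off-diagonal entries are $\sqrt{-1}\,\sin s_e$, real parts give $\langle f,g*f\rangle\ge-\theta\sum s_e^2$ for $f(x)=\sum_{e\ni x}s_e$. Taking $s_{xy}=u(x)\mp u(y)$, for a real Fourier mode $u$, gives the two bounds.

For the last claim assume $\nu\le0.01$. We have $1-\nu=\frac{2d}V\sum_\kappa D(\kappa)\hat g(\kappa)$. As $S$ is balanced, the modes $0$ and $\pi=(\pi,\dots,\pi)$ together contribute $2d\,\EE|S|^2/(\lambda V)^2$. The others contribute at most $\theta(I_d+o(1))$, where, for normalized Lebesgue measure,
\[ I_d=\int\frac{|D|}{1-|D|}\le r_d+\sqrt{r_d(1+r_d)},\qquad r_d=\int\frac{D^2}{1-D^2}, \]
by Cauchy--Schwarz. The number $r_d$ is the expected number of returns of simple random walk. It decreases with $d$, and $r_3<0.52$, $r_4<0.24$ \cite[\S5.9]{Fi}. Thus $\theta I_3<0.67\cdot1.41<0.95$, and $I_d<0.79$ for $d\ge4$. We conclude that $\EE|S|^2\ge c(\lambda V)^2$.

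Finally, superpose two independent samples. Exchanging a path preserves the total weight, so $|S|-|S'|$ is a sum of at most $(|S|+|S'|)/2$ terms $\pm2$ with independent signs. Hence $\operatorname{Var}|S|\le2\EE|S|$, and $\EE|S|\ge c\lambda V$.
\end{proof}

\begin{lemma}\label{lemma:flux}
Let $Z_t=\sum_{\bt}e^{tm\Flux_1(\bt)}$, summed over tilings of $\TT_m$. For $C/m\le t\le1$ we have $Z_t\ge Ze^{ct^2V}$.
\end{lemma}

\begin{proof}
Let $a=32/c_0$. Choose $\kappa\in\frac{2\pi}m\ZZ$ between $t/2a$ and $t/a$, and set $\lambda=c_0(1-\cos\kappa)$. Let $\psi(x)=\cos\kappa x_1$ and $Q=\sum_{x\in S}\eps(x)\psi(x)$. Translation by $e_2$ shows that $Q$ is symmetric. By Lemma~\ref{lemma:IR},
\[ \EE Q^2=\tfrac V2\big(\nu+\lambda^2\hat g(\pi+\kappa e_1)\big)\ge c_0\lambda V/4. \]
For two independent samples, $Q-Q'$ is a sum over paths of terms $\pm\Delta$ with independent signs, where $\Delta$ is the difference of $\psi$ at the two ends. Since $\log\cosh(a\Delta)\ge a\Delta^2/4$ for $|\Delta|\le2$, Jensen's inequality gives
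\[ 2\log\EE e^{aQ}=\log\EE\prod\cosh(a\Delta)\ge\tfrac a2\EE Q^2\ge4\lambda V. \]

Now take $e_1$ as vertical. Let $q$ be the diagonal matrix whose entry at a plug is its number of black vertices minus its number of white ones. Then $Aq=-qA$. Each floor is balanced, so summation by parts gives $Q=\sum_x(\psi(x+e_1)-\psi(x))J_1(x)$. Hence
\[ W\,\EE e^{aQ}=\tr\prod_{j=1}^m\Big[\prod_{x\in\cD}(1+\lambda a_x)\,Ae^{s_jq}\Big],\qquad|s_j|\le t. \]
Also $\|Ae^{sq}\|_m^m=\tr(A^me^{smq})=Z_s\le Z_t$ for $|s|\le t$, since $Z_s$ is even and convex. By \eqref{eq:holder}, $Ze^{2\lambda V}\le(1+\lambda)^VZ_t$.
\end{proof}

\section{A barrier}\label{sec:barrier}

We now show that an upper bound for $G_\Gamma$ forces a lower bound, in a direction that we can choose. Let $\eta=1/(40d)$, and let $\Lambda_a=\{x\in\ZZ^d:|x|_\infty\le a\}$.

\begin{prop}\label{prop:barrier}
For every even $m\in[\ell^2,N]$ there is a white vertex $o$, with $m/5\le|o|_\infty\le m/3$, having the following property. If $\Lambda_{m/2-2}\subseteq\Gamma\subseteq\Lambda_{m/2-1}$, $Z_\Gamma>0$ and $G_\Gamma\le N^{3d+2}$ everywhere, then
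\[ \sum_{y\in\Lambda_{\eta m}}G_\Gamma(o,y)\ge N^{-C}. \]
\end{prop}

By symmetry, the same holds for all images of $o$ under signed permutations of the coordinates.

\begin{proof}
Consider the auxiliary torus $\TT_m$, with coordinates in $(-m/2,m/2]$, and let $E=\TT_m\setminus\Lambda_{m/2-2}$. Let $\alpha_j$ count its partial tilings with exactly $j$ black holes, all in $\Lambda_{m/4}$, and $j$ white holes, all in $E$. Define $\beta_j$ likewise with $\Lambda_{\eta m}$ in place of $\Lambda_{m/4}$. Let $j_0=C_1\ell m^{d-2}$, with $C_1$ large.

\smallskip\noindent
\emph{Step 1: there is $j<j_0$ with $\alpha_j>0$ and $\alpha_{j+1}\le N^{-5d-3}\alpha_j$.}
Let $\chi$ be a smooth cutoff at scale $m$, equal to $1$ on $\Lambda_{m/4}$ and to $0$ on $E$. For a partial tiling counted by $\alpha_j$,
\[ j-\langle\nabla\chi,J\rangle=\sum_x\eps(x)\chi(x)=O(m^{d-2}). \]
Lemma~\ref{lemma:gauss} with $f=(7d+4)\ell\,\nabla\chi$ gives $Z(S)\le ZN^{-(7d+4)j}e^{C\ell^2m^{d-2}}$ for each of the at most $N^{2dj}$ sets of holes. Thus $\alpha_{j_0}\le N^{-(5d+3)j_0}\alpha_0$. Take the least $j$ with $\alpha_{j+1}\le N^{-5d-3}\alpha_j$.

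\smallskip\noindent
\emph{Step 2: there is $i>j_0$ with $\beta_i>0$ and $\beta_{i-1}\le N^C\beta_i$.}
Apply Lemma~\ref{lemma:flux} with $t=C_2\ell/m$. Fluxes below $\frac c2tm^{d-1}$ contribute at most $Ze^{ct^2V/2}$ to $Z_t$. So there is $q\ge\frac c2C_2\ell m^{d-2}$ such that at least $ZN^{-C_2q}m^{-d}$ tilings have $\Flux_1=q$.

Superpose one of them with one of the at least $Z/2$ tilings having $\Flux_1\le0$. The oriented cycles cross the slab $1\le x_1\le m/2$ forwards at least $q$ times. Trimming these crossings gives $q$ disjoint arcs, from black vertices with $x_1\in\{1,2\}$ to white vertices in $E$. After a suitable color preserving translation orthogonal to $e_1$, at least $j_1=\lceil c'q\rceil$ of them start in $\Lambda_{\eta m}$. Choose $C_2$ so that $j_1\ge2j_0$.

Cut along $j_1$ such arcs. The first partial tiling is counted by $\beta_{j_1}$. Given it, there are at most $(2d)^{2j_1}$ choices for the deleted dominoes, $Z$ for the second partial tiling, and $m^d$ for the translation. Hence $\beta_{j_1}\ge ZN^{-Cj_1}$. Since $\beta_{j_0}\le ZN^{2dj_0}$, some $i\in(j_0,j_1]$ has $\beta_{i-1}\le N^{C'}\beta_i$. Take the largest.

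\smallskip\noindent
\emph{Step 3: the choice of $o$.}
For a white vertex $o\notin E$, define $\beta_i(o)$ like $\beta_i$, but with one of the $i$ white holes at $o$ instead of in $E$.

Superpose partial tilings counted by $\beta_i$ and $\alpha_j$. As $i>j$, some path joins a black hole of the first to a white hole $y\in E$ of the first. Let $u$ be its last black vertex in $\Lambda_{m/4}$ and let $o$ precede $u$. The domino $ou$ belongs to the first partial tiling. Delete it and exchange the path from $u$ to $y$. The results are counted by $\beta_i(o)$ and $\alpha_{j+1}$, and the procedure is injective given $ou$. Hence $\beta_i\alpha_j\le2d\,\alpha_{j+1}\sum_o\beta_i(o)$. By Step 1, some $o$ with $m/5\le|o|_\infty\le m/3$ satisfies
\begin{equation}\label{eq:barrier}
\beta_i(o)\ge N^{4d+3}\beta_i/2d.
\end{equation}

\smallskip\noindent
\emph{Step 4: comparison.}
This is the switching argument of the Simon--Lieb inequality for dimers \cite{HLRU}. Superpose a tiling of $\Gamma\subset\TT_m$ with a partial tiling counted by $\beta_i(o)$. The path from $o$ ends at a black hole $y\in\Lambda_{\eta m}$, or at a white vertex outside $\Gamma$, which lies in $E$. In the second case delete its last edge, so that it ends at a black vertex $y\in\Gamma$. Exchange the path. We obtain
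\[ \beta_i(o)\le\beta_{i-1}\sum_{y\in\Lambda_{\eta m}}G_\Gamma(o,y)+2d\,\beta_i\sum_{y\in\Gamma}G_\Gamma(o,y). \]
The last term is at most $2dN^{4d+2}\beta_i$. Conclude by \eqref{eq:barrier} and Step 2.
\end{proof}

\section{Current through a cut}\label{sec:cut}

In the absence of rough cubes, little current crosses the boundary of a large set. We draw two consequences, in the spirit of the patching theorem of \cite{CSW}.

Let $r$ be large, $R=r^2$ and $h=R\log^2R$. Let $Y=\prod Y_i\subset\ZZ^d$ be a box of diameter at most $R\log^3R$, and set
\[ \chi(z)=\prod_i\frac1{\cosh(\operatorname{dist}(z_i,Y_i)/R)}. \]
Then $|\nabla\chi|\le C\chi/R$ and $|\nabla^2\chi|\le C\chi/R^2$. For $X\subseteq\ZZ^d$ and a partial tiling $\bt$ of $\ZZ^d$, set $\chi(X)=\sum_{z\in X}\chi(z)$ and
\[ p(X)=\sum\chi(z),\qquad\Phi(X)=\sum\eps(z)\chi(z)\big(2d\,[zz'\in\bt]-1\big). \]
These two sums run over edges $zz'$ with $z\in X$ and $z'\notin X$. Write $p=p_b+p_w$ according to the color of $z$. The $L^1$ Poincar\'e inequality, applied one coordinate at a time, gives
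\begin{equation}\label{eq:cheeger}
\min\{\chi(X),\chi(X^c)\}\le C(R+\operatorname{diam}Y)\,p(X).
\end{equation}

\begin{lemma}\label{lemma:cut}
Suppose $\bt$ has holes $S$ and no rough cube of side $r$ within distance $h/4$ of $Y$. Then $|\Phi(X)|\le p(X)/10+C\chi(S)+1$ for all $X$.
\end{lemma}

\begin{proof}
Passing to $X^c$ changes $|\Phi|$ and $p$ by $O(p/R)$. So by \eqref{eq:cheeger} we may assume $\chi(X)\le CpR\log^3R$. The numbers $2d[e\in\bt]-1$ sum to zero around every covered vertex. Summation by parts gives
\[ \Phi(X)=\sum_{i,z}\big(2dJ_i(z)-\eps(z)\big)\,1_X(z)\nabla_i\chi(z)+O(p/R+\chi(S)). \]
Partition $\ZZ^d$ into cubes of side $r$. Those not covered by the hypothesis contribute $o(1)$ as $r\to\infty$. On each of the others, replace $1_X\nabla_i\chi$ by its mean. The total error is $O(rp/R+r\chi(X)/R^2)$, and what remains is $O(r^{-1/8}\chi(X)/R)$. Both are $o(p)$.
\end{proof}

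A set $S\subset\TT_N$ is \emph{sparse} if $|S|\le\ell^2$ and every ball of radius $\ell^3$ contains at most two of its points.

\begin{lemma}\label{lemma:short}
Let $S$ be sparse and let $\bt\in\cT(S)$ have no rough cube of side $\ell^8$. Let $x$ be white and $y$ black, both outside $S$, with $|x-y|\le\ell^{16}$. Then they are joined by an alternating path of length $O(\ell^{16})$ which starts and ends with dominoes.
\end{lemma}

\begin{proof}
Lift $\bt$ to $\ZZ^d$. Take $r=\ell^8$ and $Y=\{x\}$. Let $A_1$ consist of the partner of $x$, and let $A_{t+1}\supseteq A_t$ consist of the partners of the covered neighbors of $A_t$.

If a nonempty set $A$ of black vertices has neighborhood $A'$, then $A\cup A'$ has $2d(|A'|-|A|)$ boundary edges. The edge isoperimetric inequality gives $|A'|-|A|\ge|A\cup A'|^{1-1/d}>3$. For $t\le\ell^3/2$ we meet at most two holes, and afterwards $|A_t|^{1-1/d}$ is much larger than $|S|$. Thus $|A_t|\ge ct^d$ for $t\le R$. Starting from $y$ we similarly reach a set $B$ of at least $cR^d$ white vertices in $R$ steps.

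Let $X_t$ be the union of the dominoes meeting $A_t$. Suppose $t\ge R$ and $X_t\cap B=\emptyset$. By \eqref{eq:cheeger}, $p(X_t)\ge cR^{d-1}$. No domino leaves $X_t$, so $\Phi=p-2p_b$, and Lemma~\ref{lemma:cut} gives $p_b\ge cR^{d-1}$. An edge counted by $p_b$ ends at a hole or in $X_{t+1}\setminus X_t$. Hence $\chi(X_{t+1})-\chi(X_t)\ge cR^{d-1}$. As $\chi(\ZZ^d)=O(R^d)$, the set $X_t$ meets $B$ for some $t=O(R)$. Join the two alternating walks and erase loops.
\end{proof}

Take $e_d$ as vertical. A \emph{brick} is a box of height $h$ whose other sides equal $10d^2h$. Its \emph{core} is the part of its middle floor at distance at least $h$ from its vertical faces.

\begin{lemma}\label{lemma:empty}
Suppose a tiling has no rough cube of side $r$ in a brick. Then the dominoes contained in the brick can be rearranged so that none is contained in the core.
\end{lemma}

\begin{proof}
Let $Y$ be the core and $\Gamma$ the region covered by those dominoes. Forbid the edges contained in $Y$. If the claim fails, Hall's theorem gives a set $A\subset\Gamma$ of black vertices whose neighborhood $A'$ in $\Gamma$, through allowed edges, is smaller than $A$. Let $X=A\cup A'$.

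More dominoes leave $X$ from black vertices than from white ones. The former are forbidden edges, on which $\chi=1$. Hence $\Phi(X)\ge2d+p_w-p_b$.

Up to $o(1)$ from the boundary of the brick, $p_b$ counts forbidden edges $bw$ with $b\in A$ and $w\notin A'$. For each of them, $b\pm e_d\in A'$ and $w\pm e_d\notin A$. This gives two edges counted by $p_w$, so $p_w\ge1.9\,p_b-o(1)$. Thus $\Phi(X)\ge p/10+2d-o(1)$, contradicting Lemma~\ref{lemma:cut}.
\end{proof}

\section{Creating and filling holes}\label{sec:holes}

We return to $\TT_N$. For a box $B$, let $\Gamma_B(\bt)$ be the region covered by the dominoes of $\bt$ contained in $B$. The other dominoes form the \emph{exterior}. Two vertices $x,y$ are \emph{deep} in $B$ if their distances to $B^c$ exceed $\ell^{17}+|x-y|/\ell$.

\begin{prop}\label{prop:holes}
Let $S$ be sparse and let $B$ be a box with sides at most $N/2$. For all but $e^{-\ell^{20}}Z$ elements $\bt\in\cT(S)$, the region $\Gamma=\Gamma_B(\bt)$ satisfies
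\[ G_\Gamma(x,y)\ge e^{-\ell^{17}} \]
for every deep pair $x,y\notin S$ with $x$ white and $y$ black.
\end{prop}

\begin{proof}
A \emph{block} of scale $m$ is a set $Q=z+\Lambda_{m/2-1}$ disjoint from $S$, where $z$ is black and $m\in[\ell^2,N/2]$ is a power of $2$. It is \emph{bad} for $\bt$ if $G_{\Gamma_Q(\bt)}>N^{3d+2}$ somewhere.

Fix $j$ disjoint blocks and sum over the dominoes not contained in any of them. The number of $\bt$ for which all are bad is at most
\[ N^{-(3d+2)j}\sum Z(S\cup\{x_1,y_1,\dots,x_j,y_j\})\le N^{-(d+2)j}Z, \]
by Lemma~\ref{lemma:gauss}. There are at most $N^{d+1}$ blocks. Call $\bt$ \emph{good} if it has no $\ell^{20}$ disjoint bad blocks and no rough cube of side $\ell^8$. With Corollary~\ref{coro:rough}, all but $\frac12e^{-\ell^{20}}Z$ elements of $\cT(S)$ are good. It therefore suffices to treat an exterior of $B$ at least half of whose completions are good. Fix one, and write $G=G_\Gamma$.

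\smallskip\noindent\emph{Short distances.}
If $|x-y|\le\ell^{16}$, switch the path of Lemma~\ref{lemma:short} in each good completion. The path stays in $B$, and there are $e^{O(\ell^{16})}$ possible paths. Hence
\begin{equation}\label{eq:short}
G(x,y)\ge e^{-C\ell^{16}}.
\end{equation}
This only requires depth $\ell^{17}/2$.

\smallskip\noindent\emph{Steps.}
A block contained in $\Gamma$ is an \emph{obstacle} if it is bad for more than $3/4$ of the completions. It is then bad for more than half of the good ones. So a disjoint family of obstacles has fewer than $2\ell^{20}$ members. The \emph{markers} of scale $m$ are the points of $S$ and the centers of a maximal disjoint family of obstacles of that scale. Over all scales there are $O(\ell^{21})$ markers.

For white vertices, write $u\to u'$ if $G(u,v)\ge N^{-C}$ for some neighbor $v$ of $u'$. Suppose $u$ is farther than $2dm$ from $B^c$ and from the markers of scale $m$. Let $o$ be any of the vectors of Proposition~\ref{prop:barrier}. The block $Q$ centered at $u-o$ is not an obstacle, and $G(u,v)$ is at least the average of $G_{\Gamma_Q}(u,v)$ over completions. Thus $u\to u'$ for some $u'$ with $|u'-(u-o)|_\infty\le\eta m+1$.

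Given a point $p$, we can choose $o$ with $\langle o,u-p\rangle\ge m|u-p|/(5\sqrt d)$. By the choice of $\eta$, the step then decreases $|u-p|$ by at least $cm$, as long as $|u-p|\ge C_1m$.

\smallskip\noindent\emph{Long distances.}
Let $|x-y|>\ell^{16}$. Choose $z$ uniformly in the $(d-1)$-dimensional disk of radius $|x-y|/2\ell$, centered at $(x+y)/2$ and orthogonal to $x-y$. Consider the points $p$ of the broken line $xzy$ at distance at least $\ell^{16}/2$ from both ends. Let $m(p)$ be the largest power of $2$ not exceeding $\ell^{-13}\min\{|p-x|,|p-y|\}$.

Fix a large constant $C_2$. A marker of scale $m$ can be within $C_2m$ of a point $p$ with $m(p)=m$ only if $z-x$ or $z-y$ lies in a given cone of aperture $O(\ell^{-13})$. This has probability $O(\ell^{-12(d-1)})=O(\ell^{-24})$. So we can fix $z$ for which it happens for no marker.

Choose points $p_0,\dots,p_n$ running along this part of the line, with $|p_{i+1}-p_i|\le m(p_i)$ and $n=O(\ell^{14})$. From a white vertex within $C_1m(p_i)$ of $p_i$, boundedly many steps of scale $m(p_{i+1})$ lead to one within $C_1m(p_{i+1})$ of $p_{i+1}$. Multiply all these bounds by means of Lemma~\ref{lemma:triangle}, using \eqref{eq:short} at the two ends. We get $G(x,y)\ge N^{-C\ell^{14}}e^{-C\ell^{16}}\ge e^{-\ell^{17}}$.
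\end{proof}

We use the proposition through the following notion. Let $S,S'$ be sparse sets which differ by adding or removing two vertices of opposite colors. Assume these vertices and their neighbors form deep pairs in $B$. The corresponding \emph{operation} keeps the exterior of $\bt\in\cT(S)$ and chooses a uniform completion in $\cT(S')$. It \emph{fails} if the number of completions in $\cT(S')$ is less than $e^{-\ell^{17}}$ times the number in $\cT(S)$.

A random partial tiling, possibly undefined on some event, has \emph{density at most $K$} if it takes each value with probability at most $K/Z$.

\begin{coro}\label{coro:op}
If the input of an operation has density at most $K$, then it fails with probability at most $Ke^{-\ell^{20}}$, and its output has density at most $Ke^{\ell^{17}}$.
\end{coro}

\begin{proof}
The second claim is immediate. For adding holes, the first is Proposition~\ref{prop:holes}. To remove two holes, create a new hole next to each and insert two dominoes.
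\end{proof}

\section{From large boxes to small boxes}\label{sec:halve}

Fix a pseudometric $\rho\le1$. Let $\cE(B)=\EE\rho(\bt,\bt')$, where $\bt$ is a uniform tiling and $\bt'$ is a uniform tiling with the same exterior. Let $\cE(s)$ be the maximum of $\cE(B)$ over boxes with sides at most $s$.

Suppose two random tilings $\bs,\bs'$ have densities at most $K$ and the same exterior with respect to $B$. Comparing both with a common uniform completion gives
\begin{equation}\label{eq:compare}
\EE\rho(\bs,\bs')\le2K\cE(B),
\end{equation}
where the expectation is restricted to the event that both are defined.

\begin{lemma}\label{lemma:halve}
$\cE(N/4)\le e^{C\ell^{18}}\big(\cE(\ell^{18})+e^{-\ell^{20}}\big)$.
\end{lemma}

\begin{proof}
Let $\ell^{18}\le s\le N/4$ and let $B$ have sides at most $1.1s$. Choose a direction. The middle layer divides $B$ into two halves, both containing that layer. Enlarge the layer and the halves by $s/(20d)$ on every side, obtaining boxes $B_0,B_1,B_2$. We claim that
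\begin{equation}\label{eq:halve}
\cE(B)\le N^Ce^{\ell^{17}}\big(\cE(B_1)+\cE(B_2)+e^{-\ell^{20}}\big).
\end{equation}
Applying this once in each direction bounds $\cE(s)$ in terms of $\cE(2s/3)$. Then $O(\ell)$ iterations prove the lemma.

Let $\bt,\bt'$ be as in the definition of $\cE(B)$, and $\Gamma=\Gamma_B(\bt)$. Exchange their cycles one at a time, in an order depending only on $\bt\cup\bt'$. For each $i$, the tiling obtained after $i$ exchanges has density at most $1$.

In each cycle, mark the dominoes of $\bt$ which meet the middle layer. A cycle with at most one marked domino lies in $B_1$ or in $B_2$. For any other cycle, choose a marked domino $e$ by Corollary~\ref{coro:start}. Let $e'$ run through the other marked dominoes in cyclic order, and insert in our sequence the first partial tiling obtained by cutting from $e$ to $e'$.

Given $e,e'$ and this partial tiling, the pair $(\bt,\bt')$ is determined by the second partial tiling. For the latter there are at most $Z_\Gamma(\{w(e),b(e')\})\le2Z_\Gamma$ choices. Each pair has probability $1/(ZZ_\Gamma)$. So, for fixed $e,e'$, the inserted partial tiling has density at most $2$. Remove its two holes by an operation in $B_0$.

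By Corollary~\ref{coro:op}, some operation fails with probability at most $N^Ce^{-\ell^{20}}$. Otherwise we get a sequence of at most $N^C$ tilings from $\bt$ to $\bt'$, each of density at most $N^Ce^{\ell^{17}}$. Between consecutive marked dominoes a cycle stays on one side of the middle layer. Hence consecutive tilings agree outside $B_1$ or outside $B_2$. Now \eqref{eq:compare} gives \eqref{eq:halve}.
\end{proof}

\section{From the torus to large boxes}\label{sec:torus}

The cycles formed by two tilings of equal flux may wind around the torus many times. We switch them at several places at once, so that the windings cancel.

\begin{fact}[\cite{HR}]\label{fact:HR}
Given $n$ integrable functions on an interval, it can be cut at no more than $n$ points and the parts divided into two sets over which each function has equal integrals.
\end{fact}

\begin{fact}[\cite{Ha}]\label{fact:Ha}
If the vertices of a graph of maximum degree $\Delta\ge1$ are partitioned into classes of size at least $2\Delta$, then some independent set meets every class.
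\end{fact}

\begin{lemma}\label{lemma:order}
Let $v_1,\dots,v_n\in\RR^d$, $n\ge2$, have norms at most $b$ and sum zero. The indices can be added one at a time so that every intermediate set $I$ is a union of $O(\log n)$ intervals and $|\sum_{i\in I}v_i|=O(b\log n)$.
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:HR} to the $d$ coordinates and the constant $1$, and round the cuts. This divides a list into two sublists, halving the sum up to $O(b)$ and the length up to $O(1)$. Repeat until the lengths are bounded. We get a binary tree of depth $O(\log n)$ in which every list has sum $O(b)$.

Add the leaves from left to right. Each intermediate set consists of at most one list per level and boundedly many other indices. These lists are delimited by the $O(\log n)$ cuts made at the ancestors of the current leaf.
\end{proof}

\begin{lemma}\label{lemma:torus}
For independent uniform tilings $\bt,\bt'$,
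\[ \EE\big[\rho(\bt,\bt');\ \Flux(\bt)=\Flux(\bt')\big]\le e^{C\ell^{18}}\big(\cE(N/4)+e^{-\ell^{20}}\big). \]
\end{lemma}

\begin{proof}
Divide $\TT_N$ into $M^d$ nearly equal \emph{cells}, where $M$ is a large constant. They are the vertices of a coarse torus. For each ordered pair $(c,c')$ of adjacent cells, reserve $\ell^{3/2}$ white vertices in $c$ and as many black ones in $c'$. Choose all reserved vertices more than $3\ell^3$ apart.

\smallskip\noindent\emph{Pieces.}
Let $\bt,\bt'$ have equal flux and let $b=\ell^{3d+2}$. A cycle with fewer than $2b$ dominoes of $\bt$ is a single \emph{piece}. Divide every other cycle into runs of between $b$ and $2b$ such dominoes. By Fact~\ref{fact:Ha} we can mark one domino in each run, so that marked dominoes are more than $3\ell^3$ from each other and from the reserved vertices. The arcs between consecutive marked dominoes are also pieces.

List the pieces cycle by cycle, ordering the cycles by a rule depending only on $\bt\cup\bt'$. Measure the displacement of a piece between the black ends of its marked dominoes; short cycles have displacement zero. The total displacement is $N(\Flux(\bt)-\Flux(\bt'))=0$. Add the pieces in the order given by Lemma~\ref{lemma:order}.

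For an intermediate set $I$, exchange the cycles contained in $I$ and cut along the remaining maximal arcs of $I$. Let $\bt_I$ be the first resulting partial tiling. It has $O(\ell)$ holes. Assign each marked domino, and any hole on it, to the cell of its black end.

\smallskip\noindent\emph{Coarse chains.}
To each arc piece associate a shortest coarse path from the cell of its first domino to that of its last. Let $\gamma_I$ be the sum of these paths over $I$, an integral $1$-chain. Its boundary and its total displacement have size $O(\ell)$. On a torus, these two data determine a chain modulo boundaries of squares. So $\gamma_I$ is homologous to a chain $\gamma$ of size $O(\ell)$. We can take $\gamma=0$ both for the first set $I$ and for the last.

The coarse torus is fixed, so two homologous chains of size $O(\ell)$ differ by $O(\ell)$ boundaries of squares. We thus obtain a sequence of at most $N^C$ pairs $(I,\gamma)$, with $\gamma$ homologous to $\gamma_I$ and of size $O(\ell)$. Each step either adds a piece together with its coarse path, or changes $\gamma$ by the boundary of a square.

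\smallskip\noindent\emph{Closing.}
We turn $(I,\gamma)$ into a tiling by the following \emph{tasks}. First, for each coarse edge carrying $a>0$ units of $\gamma$ from $c$ to $c'$, add holes at the first $a$ pairs of vertices reserved for $(c,c')$. Every cell now has equally many black and white holes assigned to it. Next, for each cell, remove its holes in pairs, in a fixed order. Each task consists of operations in a box of $5^d$ cells around its edge or cell. There are $O(\ell)$ operations in all, and all sets of holes are sparse. The first and last pairs need no operations, and yield $\bt$ and $\bt'$.

Schedule the tasks in rounds of pairwise disjoint boxes, with the number of rounds bounded independently of $M$. Use the same randomness for all pairs $(I,\gamma)$: for each operation of each task and each tileable region, choose a uniform tiling in advance. For consecutive pairs, the inputs and the instructions differ only in a cluster of boundedly many cells. In each round the difference spreads by boundedly many cells. So, for large $M$, consecutive results agree outside a box of side $N/4$.

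\smallskip\noindent\emph{Densities.}
Record the dominoes deleted in cutting, the chain $\gamma$, and the $O(\ell)$ intervals of exchanged cycles. There are $e^{O(\ell^2)}$ possible records. Given the record and $\bt_I$, the pair $(\bt,\bt')$ is determined by the second partial tiling, for which there are at most $Z$ choices. So, for a fixed record, $\bt_I$ has density at most $1$.

By Corollary~\ref{coro:op}, every result has density at most $e^{C\ell^{18}}$, and some operation fails with probability at most $e^{C\ell^{18}-\ell^{20}}$. Apply \eqref{eq:compare}, summing over the steps and the possible boxes.
\end{proof}

\section{From small boxes to local moves}\label{sec:local}

We now use extra vertical space and Hamiltonian paths, as in \cite{KS}. The torus has no extra space, but a typical tiling can be made to yield some.

\begin{fact}[\cite{Th}]\label{fact:planar}
Any two tilings of a simply connected planar region are joined by flips.
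\end{fact}

\begin{lemma}\label{lemma:local}
There is $k_0$ with the following property for $k\ge k_0$. Let $B$ be a cube of side $s=\ell^{18}$. For all but $e^{-\ell^{20}}Z$ tilings $\bt$, every tiling $\bt'$ with the same exterior is joined to $\bt$ by local moves within distance $\ell^C$ of $B$.
\end{lemma}

\begin{proof}
Take $e_d$ as vertical and write $B=\cD\times[1,s]$. Let $\cD^+$ be the box obtained by enlarging $\cD$ by $s+1$ on every side. Let $H=20s|\cD^+|^2$ and $\cR=\cD^+\times(s,s+H]$.

In a column, consecutive horizontal dominoes are an odd distance apart. If no horizontal domino lies directly on top of a given one, two flips \emph{raise} it by two floors. A \emph{chain} is a sequence of horizontal dominoes, each being the next one up in a column of its predecessor. Its \emph{slack} is the number of floors it skips, which is even.

\smallskip\noindent\emph{Creating slack.}
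Let $r$ be a large constant, and consider bricks as in Lemma~\ref{lemma:empty}, of height $h$ and width $w=10d^2h$. Take $k_0$ larger than their volume. Above floor $s$, and up to distance $\ell^C$ from $B$, arrange bricks in layers. The $a$-th layer is a grid shifted by $(aw/d)(1,\dots,1)$.

Group the layers $d$ at a time. In each group, any given column is at distance at least $w/2d$ from the sides of some brick, since each of its $d-1$ coordinates rules out at most one layer. A chain moves sideways by at most $dh+1$ while crossing a group. It therefore passes well inside the core of one of the bricks of that group.

A chain crossing $4H$ groups thus determines a sequence of $4H$ bricks. There are at most $N^dC^{4H}$ possible sequences, with $C$ independent of $r$. By Corollary~\ref{coro:rough}, any $2H$ given bricks all contain rough cubes with probability at most $(w^de^{-cr^{d-1/4}})^{2H}$. So, for large $r$, except with probability $e^{-\ell^{20}}$, every such sequence has at least $2H$ bricks without rough cubes.

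Apply Lemma~\ref{lemma:empty} to all bricks without rough cubes, using local moves. Now every chain which starts in $\cR$ and crosses $4H$ groups has slack at least $2H$.

\smallskip\noindent\emph{Gathering slack.}
For a horizontal domino $e$, let $\sigma(e)$ be the positive part of $H$ minus the least slack of a chain from a domino meeting $\cR$ to $e$. Set $\sigma(e)=0$ if there is no such chain. By the above, $\sigma$ vanishes beyond distance $\ell^C$. If $e'$ follows $e$ in a column, $g$ floors higher, then $\sigma(e')\ge\sigma(e)-(g-1)$.

For $i=1,\dots,H/2$ we can therefore raise all dominoes with $\sigma\ge2i$, from the top down. Afterwards no horizontal domino meets $\cR$. All moves so far apply equally to $\bt$ and $\bt'$.

Next consider the horizontal dominoes which, on a floor $a\in[1,s]$, come within distance $a$ of $\cD$. On these floors, any horizontal domino following one of them is again one of them. So we can raise them all by $2s$ floors, into $\cR$. They include every horizontal domino contained in $B$. The two tilings now have the same exterior with respect to $\cR$, and no domino crosses the sides of $\cR$.

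\smallskip\noindent\emph{Unfolding.}
Let $x_1,x_2,\dots$ be the Hamiltonian path of $\cD^+$ which, recursively, traverses consecutive slices in opposite orders. By induction on the dimension, if $x_i$ and $x_j$ are adjacent and $j>i+1$, then $x_{i+1}$ and $x_{j-1}$ are adjacent.

Between two floors, label each column by the color of the vertex below, reversed if a vertical domino crosses there. Labels are constant along a column, except that a horizontal domino exchanges the two labels of its columns, which are different. Conversely, different labels of adjacent columns can always be exchanged by a horizontal domino on one of the next two floors.

Take a horizontal domino over $x_ix_j$ with $j>i+1$. Raise the horizontal dominoes of $\cR$ on higher floors by $12$, and then this one by $2$. Put $u=(x_i\,x_{i+1})$, $v=(x_{j-1}\,x_j)$ and $g=(x_{i+1}\,x_{j-1})$. As $(x_i\,x_j)=uvgvu$, local moves in a $2\times2\times12$ box replace our domino by at most four dominoes along the path and at most one over $x_{i+1}x_{j-1}$.

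After at most $s|\cD^+|^2$ replacements, for which there is room in $\cR$, all horizontal dominoes in $\cR$ lie along the path. The two tilings then unfold to tilings of the same planar region, a rectangle with some squares removed from its top and bottom rows. Apply Fact~\ref{fact:planar}.
\end{proof}

\section{Proof of Theorems \ref{theo:mix} and \ref{theo:iso}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{theo:iso}]
Let $\delta(\bt)=\max_{\bs\sim\bt}\rho(\bt,\bs)$. In Lemma~\ref{lemma:local}, let $B^+$ be a cube of side $\ell^C$ containing all the moves. Outside the exceptional set, $\rho(\bt,\bt')$ is at most the sum of $\delta(\bs)$ over the tilings $\bs$ which agree with $\bt$ outside $B^+$. There are at most $(2d)^{|B^+|}$ of these. Hence
\[ \cE(\ell^{18})\le(2d)^{|B^+|}\,\EE\delta(\bt)+e^{-\ell^{20}}. \]
Combine this with Lemmas~\ref{lemma:halve} and~\ref{lemma:torus}.
\end{proof}

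\begin{proof}[Proof of Theorem \ref{theo:mix}]
We use the entropy argument of Kaimanovich and Vershik \cite{KV}. Let $(X_t)$ be the chain started from the uniform distribution, which is stationary. The mutual information $I_t=I(X_0;X_t)$ lies between $0$ and $\log Z\le CN^d$. By the Markov property, $I_t-I_{t+1}$ is the expected relative entropy of $P^t(X_1,\cdot)$ with respect to $P^{t+1}(X_0,\cdot)$. By Pinsker's inequality, there is $t<T$ with
\[ \EE\|P^t(X_1,\cdot)-P^{t+1}(X_0,\cdot)\|_{\rm TV}\le\sqrt{CN^d/T}. \]

Let $\rho(\bt,\bs)=\|P^t(\bt,\cdot)-P^t(\bs,\cdot)\|_{\rm TV}$. We have $P(\bt,\bs)\ge N^{-d-1}$ whenever $\bs\sim\bt$, including $\bs=\bt$. The triangle inequality through $P^{t+1}(\bt,\cdot)$ gives
\[ \EE\max_{\bs\sim\bt}\rho(\bt,\bs)\le N^{d+1}\sqrt{CN^d/T}. \]
For $T=\exp(\ell^{C'})$ with $C'$ large, the left side of the inequality in Theorem~\ref{theo:iso} is therefore at most $\Delta=2e^{-\ell^{19}}$.

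Suppose the tilings of flux $\phi$ form a fraction $a$ of all tilings. Since $\mu_\phi P^t=\mu_\phi$, they contribute at most $\min\{a,\Delta/a\}\le\sqrt\Delta$ to
\[ \EE\|P^t(\bt,\cdot)-\mu_{\Flux(\bt)}\|_{\rm TV}. \]
There are at most $N^{d^2}$ values of the flux, so this expectation is at most $e^{-2\ell^2}$. Markov's inequality gives the desired bound at time $t$, and the distance to $\mu_{\Flux(\bt)}$ does not increase afterwards.
\end{proof}

\end{document}
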